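# Refined topological recursion in arbitrary degree and genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Refined (β-deformed) topological recursion has been defined only for double covers of $\mathbb P^1$, and proved consistent only when the cover is rational. We construct it for covers of any degree and genus, under a mild condition on the special fibres. We also prove Osuga's conjecture on the hyperelliptic recursion in higher genus, and we show that the new recursion computes $b$-Hurwitz numbers for generic rational weights of any degree.

## 1. Introduction

### 1.1 Previous results

Chekhov and Eynard [CE] proposed a β-deformation of topological recursion [EO] in 2006. The best results since then are the following.

- Kidwai and Osuga [KO] and Osuga [O1] defined the refined recursion when $x:\Sigma\to\mathbb P^1$ has **degree two**. They proved that it produces symmetric differentials when $\Sigma=\mathbb P^1$.
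- For double covers of positive genus, Osuga proved this when $2g-2+n=1$ and conjectured the general case ([O1], restated in [O2, §2]).
- Chidambaram, Dołęga and Osuga [CDO2] showed that the recursion computes the $b$-Hurwitz numbers of Chapuy and Dołęga [CD] for four weights whose curves have degree two. They call higher degree "wide-open", because the recursion had not been defined there. For $b=0$ all rational weights are known [BDKS].

Recent work such as [FO] is still restricted to degree two. Higher-rank β-deformed loop equations appear in [BEMP, BBCC], but they lead to a different, "non-commutative" recursion, whose input is a differential operator.

Our starting point is the method of Belliard, Charbonnier, Eynard and Garcia-Failde [BCEG, §3.2]. They write Tutte's equation for ciliated maps as $P=(u-y)H-\cdots$, where $H$ and $P$ are polynomials in an auxiliary variable $u$ and $P$ depends on $z$ only through $x(z)$. They solve it by interpolating at the values of $y$ on a fibre, a technique with roots in [CEO].

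We add a cross-cap term to their equation and take it as a definition on a general curve. Interpolation still gives uniqueness and a residue formula. The main work is existence, since there are no longer any maps to guarantee symmetry.

### 1.2 The equations

Let $\Sigma$ be a compact Riemann surface with function field $\mathbb C(x,y)$, and let $r=\deg x\ge2$. Put
$$E(u;x)=\prod_{x(z)=x}(u-y(z)),\qquad E_u(z)=\partial_uE(y(z);x(z)).$$
Fix $Q\in\mathbb C$ and disjoint simple cycles $A_i$ forming half of a symplectic basis. Let $B$ be the fundamental bidifferential normalised on them.

Let $S\ni\infty$ be finite and put $X=\mathbb P^1\setminus S$. Near $s\in S$ put $\rho=x-s$, or $\rho=x$ if $s=\infty$. The curve is **admissible** if $y$ is finite over $X$, the plane curve $E=0$ is smooth over $X$, and each $s\in S$ is assigned one of two types.

- **Polar.** For any two distinct local branches $y_a,y_b$, the function $\rho\,(y_a-y_b)$ is bounded away from $0$ near $s$.
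- **Marked.** Here $s\neq\infty$, and an unramified *marked point* over $s$ is chosen. The remaining $r-1$ branches are finite and form a smooth plane curve over $s$.

Ramification of any order is allowed. Marked fibres accommodate nodes and poles of $y$, so curves in general position are admissible.

We seek symmetric meromorphic differentials $\omega_{g,n}=W_g(z_1,\dots,z_n)\prod dx_i$, for $g\in\frac12\mathbb Z_{\ge0}$ and $n\geq1$, where $x_i=x(z_i)$. The **level** of $(g,n)$ is $2g-2+n$, and *stable* means positive level. For $I=(z_1,\dots,z_n)$, the refined Tutte equation is
$$P_g(u;x(z);I)=uH_g(u;z;I)-\!\!\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\!\!W_{g_1}(z,I_1)H_{g_2}(u;z;I_2)-H_{g-1}(u;z;z,I)-Q\,\partial_xH_{g-\frac12}(u;z;I).\tag{1}$$
Here $H_g$ is meromorphic and $P_g$ is rational in $x$. For $(g,I)=(0,\emptyset)$ they are $P_0=E$ and $H_0(u;z)=E/(u-y(z))$. Otherwise they are polynomials in $u$ with $\deg P_g\le r-1$ and $\deg H_g\le r-2$, and we require, for generic $I$:

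- **(L1)** $P_g$ has no pole in $X\setminus x(I)$.
- **(L2)** $H_g$ is holomorphic at $z=z_i$ and at the marked points.
- **(L3)** If stable, $\omega_{g,n+1}(z,I)$ is holomorphic at $z=z_i$, at the marked points and on the polar fibres, and its $A$-periods vanish.

Separating the terms of top level, (1) reads
$$P_g=(u-y(z))H_g-W_g(z,I)H_0(u;z)-R_g(u;z;I),\tag{2}$$
which defines $R_g$ from lower levels.

Call $p\in\Sigma$ *eligible* if it is not marked, not in $I$ and not in a polar fibre. Suppose the fibre of $p$ contains a point $q$ that is marked or lies in $I$. For $z$ near $p$, let $\sigma_pz$ be the point near $q$ with the same value of $x$. Put
$$\Theta_p(z)=\frac{R_g(y(z);\sigma_pz;I)-R_g(y(z);z;I)}{E_u(z)}\,dx(z)\prod dx_i .$$
Here and below, terms containing $\sigma_p$ are omitted if there is no such $q$.

The initial data are $\omega_{0,1}=y\,dx$, $\omega_{0,2}=B$, and any form $\omega_{\frac12,1}$ with at most simple poles such that
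$$\operatorname{Res}_p\omega_{\frac12,1}=-\tfrac Q2\operatorname{ord}_pdx-Q\operatorname{ord}_p(y-y\circ\sigma_p)\quad\text{for all eligible }p.\tag{3}$$
Such forms exist, because the residues over $\infty$ are unconstrained.

### 1.3 Results

**Theorem A.** On every admissible curve, (1) and (L1)–(L3) have a unique symmetric solution with these initial data. The stable differentials have no residues and satisfy
$$\omega_{g,n+1}(z_0,I)=\sum_{p\text{ eligible}}\operatorname*{Res}_{z=p}\Big(\int_p^zB(z_0,\cdot)\Big)\Theta_p(z).\tag{4}$$
Only ramification points, marked fibres and the fibres through $I$ contribute. If $Q=0$, $\omega_{\frac12,1}=0$ and the non-polar ramification points are simple, the solution is that of the ordinary recursion based at those points.

Since $P_g$ and $H_g$ follow from (2) by interpolation, (4) is a closed recursion.

Osuga's setting allows some further fibres in degree two. Let $y^2\in\mathbb C(x)$, with involution $\sigma$. A ramification point is *effective* if $y\,dx$ is holomorphic there. Let $Z_+$ contain one point from each conjugate pair of unramified zeros of $y\,dx$. Take
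$$\omega_{\frac12,1}=\tfrac Q2(-dy/y+\eta),$$
where $\eta$ is anti-invariant and has at most simple poles, located at unramified zeros and poles of $y\,dx$. Write $\omega^\circ_{0,2}=B-dx_1dx_2/(x_1-x_2)^2$, and $\omega^\circ_{g,n}=\omega_{g,n}$ otherwise.

We assume that $y\,dx$ vanishes to order at most two at ramification points. Such a condition is needed even for $Q=0$: on $x=z^2$, $y=z^3$ the ordinary $\omega_{0,3}$ is not symmetric. We also choose the coordinate $x$ so that no effective point lies over $\infty$.

**Theorem B (Osuga's conjecture).** In every genus, Osuga's recursion produces symmetric meromorphic differentials. The stable ones have the following properties.

1. The form $\omega_{g,n+1}(\cdot,I)$ has no residues and no $A$-periods. Its poles lie at effective points and in $\sigma(Z_+\cup I)$.
2. The expression
$$\Pi_{g,n+1}=\omega^\circ_{g-1,n+2}(z,z,I)+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1}(z,I_1)\,\omega^\circ_{g_2}(z,I_2)+Q\,dx\,d\frac{\omega^\circ_{g-\frac12,n+1}(z,I)}{dx}$$
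is $\sigma$-invariant in $z$, and $\Pi_{g,n+1}/y\,dx$ is holomorphic at the ramification points.
3. If $\varphi$ denotes a local primitive of $y\,dx$, then $(2-2g-n)\,\omega_{g,n}(I)=\sum\operatorname{Res}\varphi\,\omega_{g,n+1}(\cdot,I)$, summed over the poles of $\omega_{g,n+1}(\cdot,I)$.

Finally, let $Q=\alpha^{-1/2}-\alpha^{1/2}$. In the normalisation of [CDO2], the $G$-weighted $b$-Hurwitz numbers $N_g(\mu)$ are defined by
$$\tau_G=\sum_\lambda\Big(\frac{\sqrt\alpha}{\hbar}\Big)^{|\lambda|}\frac{J^{(\alpha)}_\lambda(\sqrt\alpha\,\mathbf t)}{\|J^{(\alpha)}_\lambda\|^2}\prod_{\square\in\lambda}G(\hbar c_\square)=\exp\sum_{g,n,\mu}\frac{\hbar^{2g-2+n}}{n!}N_g(\mu)\prod_{i=1}^n\frac{t_{\mu_i}}{\mu_i}.$$
Here the Jack polynomials are written in power sums, and the box in column $i+1$ and row $j+1$ has $c_\square=i\sqrt\alpha-j/\sqrt\alpha$.

Let $G$ be rational, with simple zeros and poles in $\mathbb C$ and none at $0$. Put $x=G(z)/z$ and $y=z/x$, and suppose $\deg x\ge2$. If $x(\infty)\in\mathbb C^*$, assume that $x$ is unramified at $z=\infty$, mark this point, and put $c=x-x(\infty)$. Otherwise put $c=1$. With $0$ and $\infty$ polar, the curve is admissible, since $z=xy$. Take
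$$\omega^\circ_{\frac12,1}=-\tfrac Q2\,d\log\big(z^2x'(z)\big),\qquad \omega_{\frac12,1}=\omega^\circ_{\frac12,1}+Q\,d\log c .$$
This satisfies (3). Define the other $\omega^\circ_{g,n}$ as above.

**Theorem C.** For all $(g,n)$, the differentials of Theorem A expand at $z_i=0$ as
$$\omega^\circ_{g,n}=\sum_{\mu_1,\dots,\mu_n\ge1}N_g(\mu)\prod_i x_i^{-\mu_i-1}dx_i .$$

We do not treat logarithmic spectral curves or Hurwitz numbers with internal faces.

## 2. Interpolation and uniqueness

We use a standard fact.

**(∗)** Let $e(u;x)$ be monic in $u$, have holomorphic coefficients, and define a smooth curve. Then $f\mapsto f(y;x)\,dx/e_u$ is a bijection from polynomials of degree less than $\deg e$ with holomorphic coefficients onto holomorphic forms on the curve.

Indeed, $dx/e_u$ has no zeros or poles, and each holomorphic function on the curve is uniquely such a polynomial in $y$.

**Lemma 1.** Given the lower levels, any meromorphic $\omega=\omega_{g,n+1}(\cdot,I)$ determines unique $P_g,H_g$ satisfying (2). They satisfy (L1) and (L2) if and only if $\omega-\Theta_p$ is holomorphic at every eligible $p$.

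*Proof.* Setting $u=y(z)$ in (2) gives
$$P_g(y(z);x;I)=-E_u(z)W_g(z,I)-R_g(y(z);z;I).$$
These $r$ values on a fibre determine $P_g$, and division by $u-y(z)$ gives $H_g$. By (∗), this also proves the claim over $X\setminus x(I)$.

On a fibre through a point $q$ that is marked or lies in $I$, write (2) at $\sigma_pz$ and set $u=y(z)$. Since $H_0(y(z);\sigma_pz)=0$, we get
$$\omega-\Theta_p=-\frac{H_g(y(z);\sigma_pz;I)}{\partial_uH_0(y(z);\sigma_pz)}\,dx\prod dx_i .$$
Now apply (∗) to $e=H_0(u;\sigma_pz)$. ∎

For $(0,2)$ we have $R=0$, so $B$ satisfies these conditions. For $(\frac12,1)$ we have $R=Q\,\partial_xH_0$, so
$$\Theta_p=Q\sum_{z'\ne z,\ x(z')=x(z)}\frac{dy(z')}{y(z)-y(z')}-Q\frac{dy(z)}{y(z)-y(\sigma_pz)} .$$
This has at most a simple pole, with residue (3), so $\omega_{\frac12,1}$ satisfies them too.

At stable levels, Lemma 1 and (L3) prescribe all principal parts and $A$-periods. This proves uniqueness. It also gives (4), by Cauchy's formula on $\Sigma$, once we have a residue-free solution.

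## 3. Fields

We shall first construct symmetric correlators of the coefficients of $P$, and then recover $\omega_{g,n}$ by factorising $P$.

### 3.1 Systems

A **system** on an open set $U\subset\mathbb C$, with generators $\phi_1,\dots,\phi_r$, is a family of functions $\langle\phi_{k_1}(x_1)\cdots\phi_{k_n}(x_n)\rangle_g$. They are meromorphic on $U^n$, have poles only on diagonals, and are symmetric in the insertions. We regard $\sum_g\hbar^{2g-2+2n}\langle\cdots\rangle_g$ as cumulants. The *classical value* of $\phi$ is $\langle\phi\rangle_0$.

Write $\Phi$ for a list of further insertions, called spectators. *Composite fields* are formed by sums, by $\partial=\partial_x$, and by three rules.

- A holomorphic function is a field whose only nonzero correlator is its classical value.
- $\langle(\hbar\phi)\,\Phi\rangle_g=\langle\phi\,\Phi\rangle_{g-1/2}$.
- $\langle(\phi\psi)(x)\,\Phi\rangle_g$ is the constant term in $x'-x$ of
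$$\langle\phi(x')\psi(x)\Phi\rangle_{g-1}+\sum_{g_1+g_2=g,\ \Phi_1\sqcup\Phi_2=\Phi}\langle\phi(x')\Phi_1\rangle_{g_1}\langle\psi(x)\Phi_2\rangle_{g_2}.$$

The last rule is the normally ordered product, written for cumulants. Operations at different insertions commute. Fields with the same correlators are identified. Counting levels in these rules gives two facts.

**(T) Triangularity.** Let $F$ be a composite of the $\phi_k$ in which $\partial$ occurs only as $\hbar\partial$. At levels $\ge0$, the correlator $\langle F\,\Phi\rangle_g$ is the classical linearisation of $F$ applied to the $\langle\phi_k\Phi\rangle_g$, plus an expression in lower levels.

**(S) Spectators.** For nonempty $\Phi$, the correlator $\langle\phi(x)\Phi\rangle_g$ is obtained from correlators $\langle\phi(x)\Phi'\rangle_{g'}$ of no greater level, with $\Phi'$ a nonempty list of generators. Only linear operations in the variables other than $x$ are used. So linear conditions in $x$ need only be checked with generators as spectators. The same applies to conditions on two insertions.

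There is also a **Hensel lemma**. Consider $r$ equations $F(\psi)=\phi$, with $F$ as in (T). Suppose they have a classical solution with invertible Jacobian $M$. Start from it and iterate $\psi\mapsto\psi+M^{-1}(\phi-F(\psi))$. By (T), each step fixes one more level. So the correlators stabilise and define a solution, which is unique by (T). We call such limits fields as well; (T) and (S) persist for them.

### 3.2 The Miura factorisation

Let $\mathcal O_n$ be the ring of rational functions in $x_1,\dots,x_n$ with poles only at $x_i\in S$ and $x_i=x_j$. A **rational system** is a system on $X$ with generators $P^1,\dots,P^r$ and correlators in $\mathcal O_n$, such that $P(u)=u^r+\sum P^ku^{r-k}$ has classical value $E$.

A **chart** is a finite disjoint union of discs in $X$ avoiding the branch points, with an ordering $y_1,\dots,y_r$ of the branches on each disc. On a chart, the Hensel lemma defines fields $J_a$ with classical values $y_a$ by
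$$P(u)=(u-J_1-\hbar Q\partial)\cdots(u-J_r-\hbar Q\partial)\,1.\tag{5}$$
It also defines $J(z)$, with classical value $y(z)$, and $H(u;z)=u^{r-1}+\sum H^ku^{r-1-k}$ by
$$P(u)=(u-J(z)-\hbar Q\partial)\,H(u;z).\tag{6}$$
The Jacobians are invertible because the classical factors are coprime. By uniqueness, $J(z)=J_1$ for every ordering that puts the sheet of $z$ first.

The iteration for (6) has coefficients in $\mathbb C(\Sigma)$. So correlators of $J(z)$ and $H(u;z)$ are meromorphic on powers of $\Sigma$. They have poles only where some $z_i$ is ramified, some $x_i\in S$, or some $x_i=x_j$. Likewise, correlators of the $J_a$ are algebraic.

The fields $J_a$ are **free** if all their correlators are holomorphic, apart from a term $\delta_{ab}/(x_1-x_2)^2$ in $\langle J_a(x_1)J_b(x_2)\rangle_0$. Free fields obey Wick's theorem, and hence every identity of the Heisenberg vertex algebra.

We use the following theorem [FL, AM]: *for every $r$ and $Q$, the coefficients of the Miura product (5), at $\hbar=1$, freely generate a vertex subalgebra $\mathcal W(\mathfrak{gl}_r)$ of the rank $r$ Heisenberg algebra.* Thus their operator product coefficients are combinations of ordered monomials in the $P^k$ and their derivatives.

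Restore $\hbar$ by homogeneity. A monomial with $d$ derivatives at a pole of order $j$ then carries $\hbar^{j+d}$. The case $j+d=1$ does not occur, because contractions are $O(\hbar^2)$ and the elementary symmetric polynomials are algebraically independent. So there are universal composites $M_{klj}$ of the $P^i$ such that, whenever the $J_a$ are free,
$$\langle P^k(x')P^l(x)\,\Phi\rangle_g-\sum_{j\ge1}\frac{\langle M_{klj}(x)\,\Phi\rangle_g}{(x'-x)^j}\quad\text{is holomorphic at }x'=x.\tag{W}$$
The subtracted sum involves only lower levels.

**Lemma 2.**

(a) On a chart, the $P^k$ satisfy (W) up to level $m$ if and only if the $J_a$ are free up to level $m$. In particular, freeness does not depend on the ordering.

(b) If a rational system satisfies (W) below level $m$, its level $m$ correlators can be replaced by elements of $\mathcal O_n$ so that (W) also holds at level $m$.

*Proof.* (a) By induction, assume both properties below level $m$. Choose a free system $J'$ that agrees with $J$ below level $m$, and define $P'$ by (5). By (T), at level $m$,
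$$\langle P\cdots P\rangle_g-\langle P'\cdots P'\rangle_g=M^{\otimes n}\big(\langle J\cdots J\rangle_g-\langle J'\cdots J'\rangle_g\big),$$
where $M$ is the invertible Jacobian. Since $P'$ satisfies (W), condition (W) for $P$ says that the left side is holomorphic. Freeness of $J$ says that the right side is.

(b) Take a chart consisting of one disc $U$, and let $f$ be a level $m$ correlator of $P'$. By (W), its polar coefficients along each diagonal lie in $\mathcal O_{n-1}$.

Subtract from $f$ its principal parts in $x_1$ at $x_2,\dots,x_n$. These lie in $\mathcal O_n$. The remainder has no pole involving $x_1$, and its polar coefficients still lie in $\mathcal O_{n-1}$. Repeat with $x_2$, $x_3$, and so on. This writes $f$ as an element of $\mathcal O_n$ plus a function holomorphic on $U^n$.

Take the rational parts and symmetrise them. They satisfy (W) on $U^n$, and hence everywhere by analytic continuation. ∎

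Part (a) does not use rationality. It also lets us assume that the $J_a$ are free at all levels when proving a statement about levels $\le m$.

## 4. Changing the order of the sheets

For $Q\neq0$ the fields $J_a$ depend on the ordering. The change is a semiclassical form of the reflection operator of [MO], and we need to know its shape.

Let $\mathcal K$ be the differential algebra generated by symbols $j_a$ and by $(j_a-j_b)^{-1}$. Let $\mathcal R\subset\mathcal K$ be the subalgebra generated by
$$\frac1{j_a-j_b}\qquad\text{and}\qquad\frac{\partial^k(j_a-j_b)}{j_a-j_b}.$$
It is stable under $\partial$ and under all $\partial/\partial j_a^{(k)}$.

For free $J$ and $F\in\mathcal K$, define the field ${:}F{:}$ as follows. Expand $F$ in a Taylor series at $j=y$, and replace each monomial by the Wick product of the fields $\partial^k(J_a-y_a)$. A monomial of degree $d$ contributes only at levels $\ge d-1$, so this is well defined. The same definition applies to $\log(j_a-j_b)$.

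Wick's theorem gives ${:}F{:}\,{:}F'{:}={:}F*F'{:}$, where $F*F'=FF'+O(\hbar^2)$. The corrections are products of derivatives of partial derivatives of $F$ and $F'$. Each power of $\hbar$ adds one derivative and lowers the degree in $j$ by one. Modulo functions holomorphic at $x_1=x_2$, Wick's theorem also gives
$$\langle{:}F{:}(x_1)\,J_b(x_2)\,\Phi\rangle_g\equiv\sum_k\Big\langle{:}\frac{\partial F}{\partial j_b^{(k)}}{:}(x_1)\,\Phi\Big\rangle_g\,\partial_{x_1}^k\frac1{(x_1-x_2)^2}.\tag{7}$$

**Lemma 3.** Let $J$ be free, and let $\tilde J_a$ be the field of sheet $a$ in another ordering.

(a) We have $\tilde J_a=J_a+\sum_{e\ge1}\hbar^e{:}F_{a,e}{:}$. The $F_{a,e}\in\mathcal R$ are universal, contain $e$ derivatives, and have degree $1-e$ in $j$.

(b) We have $\tilde J_a=J_a+\partial\,{:}\Gamma_a{:}$, where $\Gamma_a$ is $\hbar$ times a linear combination of the $\log(j_b-j_c)$, plus an element of $\hbar^2\mathcal K[[\hbar]]$.

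*Proof.* (a) Proceed by adjacent transpositions. Suppose the claim holds for an ordering in which $a$ immediately precedes $b$, and write $\tilde\jmath_a,\tilde\jmath_b\in\mathcal K[[\hbar]]$ for the two symbols. The fields $\tilde J$ are free by Lemma 2. The two factors in (5) multiply to
$$(u-\hbar Q\partial)^2-(\tilde J_a+\tilde J_b)(u-\hbar Q\partial)+\big(\tilde J_a\tilde J_b+\hbar Q\,\partial\tilde J_b\big).$$
The ordered pair $(\tilde J_b+\hbar{:}f{:},\ \tilde J_a-\hbar{:}f{:})$ gives the same two coefficients if
$$f*\tilde\jmath_a-\tilde\jmath_b*f-\hbar\,f*f+Q\,\partial(\tilde\jmath_a-\tilde\jmath_b-\hbar f)=0 .$$
This equation has the form
$$(j_a-j_b)f=-Q\,\partial(j_a-j_b)+\hbar\Psi(f),$$
where $\Psi$ preserves $\mathcal R[[\hbar]]$. It is solved recursively in $\mathcal R[[\hbar]]$, with the stated homogeneity, and $f=-Q\,\partial\log(j_a-j_b)+O(\hbar)$.

By Hensel uniqueness in rank two, the new pair is built from $\tilde J_a,\tilde J_b$ alone. So it has no poles with the other fields, and substituting it leaves the product (5) unchanged. It is therefore the pair belonging to the transposed ordering.

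(b) The fields $\tilde J$ are free and generate all fields. By (S), $\langle\tilde J_a(x_1)J_b(x_2)\rangle_g$ has no residue at $x_1=x_2$.

Apply this to the free system whose only nonzero correlators are the double pole and arbitrary distinct functions $y_c$. By (7), the residue at $g=e/2$ is the derivative of
$$\frac{\delta F_{a,e}}{\delta j_b}=\sum_k(-\partial)^k\frac{\partial F_{a,e}}{\partial j_b^{(k)}},$$
evaluated at $y$. So $\delta F_{a,e}/\delta j_b$ is constant. It contains $e\ge1$ derivatives, so it is zero. Euler's identity now gives
$$(1-e)F_{a,e}\equiv\sum_bj_b\,\frac{\delta F_{a,e}}{\delta j_b}=0\pmod{\partial\mathcal K}.$$
This settles $e\ge2$. The case $e=1$ was computed in (a). ∎

**Corollary 4.** Suppose a rational system satisfies (W) up to level $m$. At those levels:

(a) The forms $\langle J(z)\Phi\rangle_g\,dx$ and $\langle P^1(x)\Phi\rangle_g\,dx$ have no residues over the insertion points of $\Phi$.

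(b) Near a pair of distinct points in an unbranched fibre over $X$, we have $\langle J(z_1)J(z_2)\Phi\rangle_g\,dx_1dx_2=d_1d_2h$, with $h$ meromorphic and singular only on $x_1=x_2$.

(c) Let $(g,\Phi)\ne(\frac12,\emptyset)$ and $p\in\Sigma$. For any ordering, $\operatorname{Res}_p\langle J(z)\Phi\rangle_g\,dx$ is the residue at $x(p)$ of the Puiseux series $\sum_a\langle J_a\Phi\rangle_g\,dx$, summed over the sheets through $p$.

*Proof.* For (a), use freeness and (S), with $J(z)=J_1$ and $P^1=-\sum J_a$.

For (b), put the sheet of $z_2$ first. Then apply Lemma 3(b) to $J(z_1)$, and (7) to $\Gamma_a$. The right side of (7) is an $x_2$-derivative.

For (c), the correlators of ${:}\Gamma_a{:}$ are algebraic except in the excluded case, so their differentials have no residue. ∎

We also need growth estimates at a polar point $s$. Write $x=s+\zeta^\nu$, or $x=\zeta^{-\nu}$ if $s=\infty$, so that all branches are meromorphic in $\zeta$. Consider correlators in which some insertions are fields $\rho J_a$, for arbitrary orderings, at points $\zeta_i$ near $0$. The other insertions are at fixed generic points.

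These correlators are meromorphic germs with poles on the hyperplanes $\zeta_i=0$ and $\zeta_i^\nu=\zeta_j^\nu$. They therefore expand into homogeneous rational functions of the $\zeta_i$. Call a germ **bounded** if it has no component of negative degree. Call a polar part $\sum_kc_k\,(\rho(x_2)/(x_1-x_2))^k$ bounded if all $c_k$ are.

**Lemma 5.** Suppose (W) holds up to level $m$. Suppose also that, at levels $0,\dots,m-1$, the forms $\langle J(z)\Phi\rangle_g\,dx$ have at most simple poles over $s$. Then the germs above are bounded at levels $0,\dots,m-1$, and their polar parts along $x_i=x_j$ are bounded at level $m$.

*Proof.* Let $F\in\mathcal R$ have $d$ derivatives and degree $d'$. Then $\rho^{d+d'}F(y)$ is bounded, because this holds for the generators of $\mathcal R$ by the polar condition. The same applies to the partial derivatives of $F$. Products, $\rho\partial$ and constant terms preserve boundedness. So a correlator containing $\rho^{d+d'}{:}F{:}$ is bounded whenever the germs of no greater level are.

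Assume boundedness at levels $0,\dots,\chi-1$, where $\chi\le m$. Every term of $\tilde J_a-J_a$ carries a factor $\hbar$, and so involves only lower levels. By Lemma 3(a) and (7), the polar parts at level $\chi$ are bounded. For the same reason, changing the ordering at one insertion changes a germ of level $\chi$ by a bounded germ.

If $\chi<m$, we may therefore assume that all insertions near $s$ are of the form $\rho J(z)$. By hypothesis the germ then has no pole along $\zeta_i=0$. A component of negative degree has no poles at all, so it vanishes. ∎

## 5. Proof of Theorem A

Lemma 2(b) leaves a holomorphic ambiguity at each level. We fix it by imposing commuting constraints, in the spirit of Airy structures [KS]. The **constraints** $\ell$ are:

- $\oint_{A_i}J(z)\,dx$;
- $\operatorname{Res}_q\xi^kJ(z)\,dx$, for $q$ marked or in a polar fibre;
- $\operatorname{Res}_q\xi^kH^i(z)\,dx$, for $q$ marked.

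Here $k\ge0$ and $\xi$ is a local coordinate at $q$. Choose the $A_i$ so that their projections avoid $S$ and the branch points and cross transversally. This choice will not matter, since the solution will have no residues.

Let $\Omega$ be the space of meromorphic forms on $\Sigma$ with poles only over $S$. By (∗), linearising (6) identifies $\mathcal O_1^{\,r}$ with $\Omega$, through $\delta P\mapsto-\delta P(y)\,dx/E_u$. Each constraint then linearises to a functional $\bar\ell$ on $\Omega$.

These functionals are the $A$-periods together with coordinates on the principal parts over $S$. For marked fibres, this is the computation in Lemma 1. Hence they determine an element of $\Omega$. They can take any finitely supported values for which the total residue vanishes. The total residue is $\bar\ell_0$, where
$$\ell_0=\sum_{q\text{ in a polar fibre}}\operatorname{Res}_qJ\,dx+\sum_{q\text{ marked}}\operatorname{Res}_q(J-H^1)\,dx .$$

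**Proposition 6.** There is a rational system satisfying (W) whose unstable $J(z)$-correlators are the initial data, and such that $\langle\ell\,\Phi\rangle_g=0$ for every constraint $\ell$, unless $\Phi=\emptyset$ and $g\le\frac12$.

*Proof.* At level $0$, take $\langle P(u)\rangle_{1/2}=P_{1/2}$ from Lemma 1, and put
$$\langle P(u;x_1)P(v;x_2)\rangle_0=\sum_{x(z_1)=x_1,\ x(z_2)=x_2}H_0(u;z_1)H_0(v;z_2)W_0(z_1,z_2).$$
Its coefficients lie in $\mathcal O_2$, because the trace of a holomorphic form is holomorphic. The two-point function of $J(z)$ is then $B$. So the $J_a$ are free at this level, and the constraints hold.

Now suppose the system is constructed below level $m\ge1$. Extend it to level $m$ by Lemma 2(b). For each $(g,n)$ of level $m$, put
$$c_\ell=\big(\langle\ell\,P^{k_2}(x_2)\cdots P^{k_n}(x_n)\rangle_g\big)_{k_2,\dots,k_n}.$$

**Step 1: $c_\ell\in\Omega^{\otimes(n-1)}$.** For a residue constraint, the entries clearly lie in $\mathcal O_{n-1}$. For a period, Corollary 4(a) lets the contour cross the fibres of the $x_i$ without changing the integral. So the entries are single-valued and again lie in $\mathcal O_{n-1}$.

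By (W), their polar coefficients on the diagonals are lower-level correlators of $\ell$ with nonempty spectators. These vanish by induction and (S).

**Step 2: $c_{\ell_0}=0$.** By Corollary 4(c) and the identity $J-H^1=-P^1$,
$$c_{\ell_0}=-\sum_{s\in S}\operatorname{Res}_s\langle P^1(x)\,P\cdots P\rangle_g\,dx .$$
This vanishes by the residue theorem and Corollary 4(a).

Only finitely many $c_\ell$ are nonzero. So there is a unique $C\in\Omega^{\otimes n}$ with $(\bar\ell\otimes1)C=c_\ell$ for all $\ell$. It is symmetric in the last $n-1$ factors.

**Step 3: $C$ is symmetric.** Let $n\ge2$. By (T), (S) and induction,
$$(\bar\ell\otimes\bar\ell'\otimes1)C=\langle\ell\,\ell'\,P\cdots P\rangle_g,$$
where $\ell$ is evaluated first. We must show that the order of evaluation is irrelevant. If the two contours have disjoint projections, this is Fubini's theorem. Three cases remain.

*Two distinct cycles.* They are disjoint on $\Sigma$, but their projections may cross. On a small rectangle around a crossing, the integrand is $d_1d_2h$ by Corollary 4(b). Both iterated integrals over the rectangle equal the alternating sum of $h$ at its corners. Fubini's theorem applies to the rest.

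*Two residues over a marked $s$.* The two orders differ by a residue at $x_1=x_2$, followed by a residue at $x_2=s$. At stable levels, $J(z)$ has no pole with $J$ or $H$ on the same sheet. Two fields $H^i$ satisfy (W) in rank $r-1$, so their polar coefficients are built from lower-level correlators of the $H^i$. These have no poles along $x=s$, by induction and by Section 2. The outer residue therefore vanishes.

*Two residues over a polar $s$,* at $q$ and $q'$, with test functions $f_1$ and $f_2$. Up to sign, the two orders differ by
$$\operatorname*{Res}_{z_2=q'}f_2(z_2)\sum_{z'}\operatorname*{Res}_{z_1=z'}f_1(z_1)\,\langle J(z_1)J(z_2)P\cdots P\rangle_g\,dx_1dx_2,$$
where $z'$ runs over the points near $q$ in the fibre of $z_2$. By Corollary 4(a), we may replace $f_1$ by $f_1-f_1(q)$. This function and all its $\rho\partial$-derivatives tend to $0$ at $q$. By Lemma 5, the inner sum is then $o(1)\,dx_2/\rho(x_2)$, and the outer residue vanishes.

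Finally, subtract $C$ from the $(g,n)$ correlators of the $P^k$. This preserves symmetry and (W). By (T), it makes every $c_\ell$ zero. ∎

Now define $W_g(I)$, $H_g(u;z;I)$ and $P_g(u;x;I)$ to be
$$\langle J(z_1)\cdots J(z_n)\rangle_g,\qquad\langle H(u;z)J(z_1)\cdots J(z_n)\rangle_g,\qquad\langle P(u;x)J(z_1)\cdots J(z_n)\rangle_g .$$
Equation (1) is (6), written in correlators. Condition (L1) follows from rationality and (S). Regularity at $z=z_i$ follows from freeness, and the rest of (L2) and (L3) is given by the constraints. The possible poles were listed in §3.2.

**Residues.** There are none over $x(I)$, by Corollary 4(a). Let $p$ lie over $X$, with ramification index $e$. Factor
$$P(u)=\sum_{i=0}^eY^i\,(u-\hbar Q\partial)^{e-i}Z(u),\qquad Y^0=1,$$
with $Z$ monic, so that the first classical factor contains exactly the branches through $p$. The classical factors are coprime at $x(p)$. So the Hensel lemma defines $Y^1$ on a full disc around $x(p)$, and its correlators with generic spectators are holomorphic there.

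On a chart that lists the sheets through $p$ first, uniqueness gives $Y^1=-(J_1+\dots+J_e)$. By Corollary 4(c), the residue at $p$ vanishes.

For an unmarked point of a marked fibre, apply the same argument to $H(u;\sigma_pz)$ in place of $P$. Its correlators have no pole at $x(p)$.

**The case $Q=0$.** Use the differentials of the ordinary recursion as correlators of free fields $J_a$. The products defining $P$ and $H$ do not depend on the ordering; they are the $\check P,\check H$ of [BCEG]. The linear and quadratic loop equations [BEO] say that $(u-J_a)(u-J_b)$ has holomorphic correlators where the sheets $a$ and $b$ meet. So (1) and (L1)–(L3) hold, and uniqueness finishes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Here $E=u^2-y^2$. Call a ramification point *Bessel* if $y\,dx$ is finite and nonzero there. Let $S$ consist of $\infty$ and the images of the poles of $y\,dx$, of its unramified zeros, and of the Bessel points. The curve is smooth over $X$. From (1) we get $P^1_{1/2}=0$ and $P^2_{1/2}=-Qy\eta/dx$, which is regular on $X$.

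**Constraints.** Fibres containing poles of $y\,dx$ are polar. For the other fibres over $S$ we specify constraints and check Step 3. In each case their linearisations are coordinates on principal parts, and they include $\operatorname{Res}_sP^1dx$. So the rest of the proof of Proposition 6 is unchanged.

*Unramified fibres.* Choose $q$ in the fibre, with $q\in Z_+$ if $y\,dx$ vanishes there, and impose the constraints of a marked point. Since $H^1=-J_2$ is itself a free field, there are no poles at $x_1=x_2$ at stable levels. So Step 3 is immediate.

*Bessel fibres.* Put
$$T=\tfrac14P^1P^1-\tfrac12\hbar Q\,\partial P^1-P^2=K^2+\hbar Q\,\partial K,\qquad K=\tfrac12(J_1-J_2).$$
Impose $\operatorname{Res}_s\rho^kP^1dx$ and $\operatorname{Res}_s\rho^{k+1}T\,dx$ for $k\ge0$. These are coordinates on principal parts because $(y\,\delta P^1+\delta P^2)\,dx/2y$ is holomorphic exactly when $\delta P^1$ and $\rho\,\delta P^2$ are.

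At stable levels $P^1$ has no pole with $P^1$ or $T$, and $T/\hbar^2$ is a Virasoro field. For two test functions $v_1,v_2$ vanishing at $s$, the two orders of evaluation thus differ by a combination of
$$\operatorname{Res}_s(v_1'v_2-v_1v_2')\langle T\,\Phi\rangle_g\,dx\qquad\text{and}\qquad\operatorname{Res}_sv_1'''v_2\,dx .$$
Both vanish, since the lower-level correlators of $T$ have at most simple poles. This includes $\langle T\rangle_0=y^2$ and $\langle T\rangle_{1/2}=Qy\eta/dx$.

So Proposition 6 holds, and it gives symmetric differentials satisfying (1).

**Property 2.** At stable levels, $P^1_g\,dx$ has no pole at the $x_i$, by freeness. It has none at the non-polar points of $S$, by the constraints. At polar points it has at most a simple pole by Lemma 5, and no residue by Corollary 4(c). So it vanishes. Also $P^1_0(x;z_1)=-(x-x_1)^{-2}$.

The coefficient of $u$ in (1) now gives $H^1_g=W^\circ_g$. The constant coefficient gives
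$$\Pi_{g,n+1}=-P^2_g\,dx^2\prod dx_i,$$
which is $\sigma$-invariant.

At a branch point, $P^2_g$ is regular if $y\,dx$ has a double zero. It has at most a simple pole in the Bessel case, and at most a double pole, as a quadratic differential, in the polar case (Lemma 5). In the last case $y\,dx$ has at least a double pole, being anti-invariant. So $\Pi_{g,n+1}/y\,dx$ is holomorphic in all three cases.

**Property 1.** By Corollary 4(c) and $P^1_g=0$, the residues over each point of $\mathbb P^1$ sum to zero. Each fibre contains at most one pole, so all residues vanish.

It remains to exclude a pole at $\sigma q$ over $\infty$ when $y\,dx$ is finite and nonzero there. On both sheets $W_{1/2}(z)=Q/x+O(x^{-2})$, and by induction the other lower-level $W^\circ$ are $O(x^{-2})$. Hence
$$2W_{1/2}W^\circ+Q\,\partial W^\circ=O(x^{-4}),\qquad W_{1/2}^2+Q\,\partial W_{1/2}=O(x^{-4}).$$
The only other lower-level term of $\Pi$ that is not $O(x^{-4})$ is $W_{1/2}/(x-x_1)^2$. It equals $Qx^{-3}+O(x^{-4})$ on both sheets. Invariance of $\Pi$ therefore gives
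$$y(z)\big(W_g(z,I)+W_g(\sigma z,I)\big)=O(x^{-4}).$$
Since $y$ has exact order $x^{-2}$, regularity at $q$ implies regularity at $\sigma q$.

**Osuga's recursion.** As in [O1], properties 1 and 2 imply his formula for $\omega_{g,n+1}(z_0,I)$, namely
$$\frac1{2\pi i}\Big(\oint_{C_+}-\oint_{C_-}\Big)\frac{\int_{\sigma z}^zB(z_0,\cdot)}{4y\,dx}\,\big(\Pi_{g,n+1}-2y\,dx\;\omega_{g,n+1}\big)(z,I).$$
Here $C_+$ encloses $z_0$, $I$, $Z_+$ and one of each pair of unramified poles of $y\,dx$. The contour $C_-$ encloses their conjugates and the ramification points.

Indeed, the term $\Pi$ contributes nothing, by property 2. For the other term, the two integrals sum to zero by the Riemann bilinear identity. Its only pole inside $C_+$ is $z_0$, which gives $\omega_{g,n+1}(z_0,I)$.

**Property 3.** Let $\delta$ be the operation that adds a variable $z'$, multiplies by $\varphi(z')$, and sums the residues at all poles in $z'$. Locally, it is integration over fixed circles. Put
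$$\epsilon_{g,n}=\delta\omega_{g,n}-(2-2g-n)\,\omega_{g,n}.$$
Both $B$ and $\omega^\circ_{0,2}$ give $\delta\omega_{0,1}=y\,dx$, so $\epsilon_{0,1}=0$. If $\epsilon$ vanishes at lower levels, the definition of $\Pi$ gives
$$2y\,dx\;\epsilon_{g,n+1}(z,I)=\delta\Pi_{g,n+1}-(2-2g-n)\,\Pi_{g,n+1}.$$
So $\epsilon_{g,n+1}$ is anti-invariant in $z$ and holomorphic at the effective points. Using fixed circles, it is holomorphic on $I$ and at the chosen points $q$, and hence at their conjugates. Only the poles of $y\,dx$ and the $A$-periods remain to be checked.

The residues at poles $z'$ that do not depend on $z$ contribute to neither. By Corollary 4(b), the residue at $z'=\sigma z$ equals $df$, where
$$f(z)=-\operatorname*{Res}_{z'=\sigma z}h\,y(z')\,dx(z').$$
The polar part of $h$ is unique, so $f$ is single-valued. Thus $df$ has no periods or residues.

In rank two, the partial derivatives of $F_{a,e}$ in (7) have degree at most $-1$ in $j_1-j_2$. The proof of Lemma 5 therefore bounds the polar part at $z'=\sigma z$ by $O(1/\rho y)$. All $\rho\partial$-derivatives of $\varphi$ are $O(\rho y)$. So $df$ has at most simple poles on polar fibres, and hence none.

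Thus $\epsilon_{g,n+1}$ is holomorphic with zero $A$-periods, so it vanishes. ∎

## 7. Proof of Theorem C

Write $G=G_+/G_-$ in lowest terms. For $k>0$ put $\mathsf J_k=\hbar k\,\partial_{t_k}$ and $\mathsf J_{-k}=\hbar t_k$, and put $\mathsf J_0=0$. Let $\mathcal L$ act on series $\sum_{k\ge0}v_kx^{-k}$ by
$$(\mathcal Lv)_k=\sum_{l\ge0}\mathsf J_{k-l}v_l-\hbar Qk\,v_k .$$
The constraints proved in [CDO1, §1.2], with their lattice-path sums written as matrix products, state that $\tau_G$ is the unique series with constant term $1$ satisfying
$$G_-(\mathcal L)\,x\mathcal L\,\tau=G_+(\mathcal L)\,\tau.\tag{8}$$

Consider families $f=(f_g(z;I))$ of meromorphic functions, symmetric in $I$ and without poles on the diagonals. Let $\hbar$ shift $g$ as before, and let $\mathbf 1$ be the family whose only nonzero component is $f_0(z;\emptyset)=1$. Define
$$(\mathcal Df)_g(z;I)=\sum W^\circ_{g_1}(z,I_1)f_{g_2}(z;I_2)+f_{g-1}(z;z,I)+Q\,\partial_xf_{g-\frac12}(z;I)+\sum_i\partial_{x_i}\frac{f_g(z;I\setminus z_i)-f_g(z_i;I\setminus z_i)}{x-x_i}.$$
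For $Q=0$ this is the edge-removal operator of [BCEG]. Put $\mathcal E=x\mathcal D$.

The $\omega^\circ_{g,n}$ are holomorphic near $z_i=0$. So their expansions define a series $\tau$, in the same way that the $N_g$ define $\tau_G$. Encode a series $v$ by the family $f$ with
$$\prod_{i\in I}\Big(\sum_kx_i^{-k-1}k\,\partial_{t_k}\Big)(v/\tau)\Big|_{\mathbf t=0}=\sum_g\hbar^{2g+|I|}f_g(z;I).$$
Under this encoding $\mathcal L$ becomes $\mathcal E$. The positive modes give the first two terms of $\mathcal D$, and the diagonal gives the third. The negative modes give the last, because
$$x\,\partial_{x_i}\frac{x^{-l}-x_i^{-l}}{x-x_i}=\sum_{k=1}^lk\,x^{k-l}x_i^{-k-1}.$$
By (8), it suffices to prove that
$$V:=G_-(\mathcal E)\,x\mathcal E\mathbf 1-G_+(\mathcal E)\mathbf 1=0 .$$
Its $(0,\emptyset)$ component vanishes, by the equation of the curve.

**Reduction.** Call a family *basic* if its components are Laurent polynomials in $x(z)$. Let $\mathcal F_k=\sum_{j\le k}\mathcal D^j(\text{basic})$. Since
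$$[\mathcal D,x]f=\hbar Qf+\text{basic},$$
multiplication by $x$ preserves $\mathcal F_k$. Moreover $x\mathcal D^k\pi\equiv\mathcal D^kx\pi$ modulo $\mathcal F_{k-1}$ for basic $\pi$.

With $H^0=\mathbf 1$ and $H^r=0$, equation (1) reads
$$cH^k=\mathcal D(cH^{k-1})+\pi_k,\qquad\pi_k=cP^k+\sum_i\partial_{x_i}\frac{(cH^{k-1})(z_i;I\setminus z_i)}{x-x_i}.$$
Each $\pi_k$ is rational in $x$. It has no pole at $x_i$ by (L2), and none elsewhere in $X$ by (L1). If there is a marked point, (1) shows that $P^k$ has at most a simple pole there, which $c$ cancels. So $\pi_k$ is basic, and $\mathcal D^r(c\mathbf 1)\in\mathcal F_{r-1}$.

Now $r=\max(\deg G_+,\deg G_-+1)$. Modulo $\mathcal F_{r-1}$, the family $V$ is a monomial in $x$ times $\mathcal D^r(c\mathbf 1)$. Hence $V=\sum_{k<r}\mathcal D^kv_k$ with $v_k$ basic.

Suppose some $v_k$ is nonzero. Choose a component $(g,I)$ where this happens with $2g+|I|$ minimal. That component of $V$ is the nonzero rational function
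$$v(z)=\sum_{k<r}y^k(v_k)_g(x;I).$$
In particular $(g,I)\neq(0,\emptyset)$. Its poles can lie only at the zeros of $zG_+G_-$ and at $\infty$. We examine these points in turn. In each case, any subset of the variables may be near the point, the others being generic.

**At a zero of $G_+$.** Here $x$ is a local coordinate, and every $W^\circ$ other than $y$ is holomorphic. So $\mathcal E$ preserves holomorphic families, and $\mathcal Ef=zf+O(x)$. Thus $v$ vanishes at this point.

**At a zero $z_*$ of $zG_-$.** Here $1/x$ is a local coordinate. Let $\mathcal C$ be the space of families for which $f\prod dx_i$ is holomorphic. Each term of $\mathcal E$ preserves $\mathcal C$.

Put $\hat z=0$ if $z_*=0$, and $\hat z=z_*-\hbar Q$ otherwise. The formula for $\omega^\circ_{\frac12,1}$ gives
$$x\mathcal E\mathbf 1\equiv\hat z\,x\mathbf 1,\qquad\mathcal E(x\mathbf 1)\equiv(\hat z+\hbar Q)\,x\mathbf 1\pmod{\mathcal C}.$$
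So $V\equiv G_-(\hat z+\hbar Q)\,\hat z\,x\mathbf 1=0$ modulo $\mathcal C$, and $v$ is holomorphic at $z_*$.

**At $z=\infty$.** We claim that $v=O(z^{\deg G_+-1})$. Let $\kappa=\deg G_+-\deg G_--1$. If $\kappa=0$, then $r=\deg G_+$ and $x(\infty)\in\mathbb C^*$, so the claim follows from the formula for $v$.

Otherwise write $x=\zeta^\kappa$, with $\zeta$ asymptotic to a multiple of $z$. Scale the $\zeta$-coordinates of any subset of the variables by $\lambda\to\infty$. For $d\ge\min(\kappa,0)$, say that $f$ has *type $d$* if $f\prod_{z_i\text{ scaled}}x_i$ is

- $O(\lambda^d)$ when $z$ is scaled, and
- $O(\lambda^{\max(d,0)})$ when it is not.

Multiplication by $z$ raises the type by one. The operator $\mathcal E-z$ preserves the type. For its first three terms, this follows from Lemma 5 and homogeneity. The last term is homogeneous when $z$ and $z_i$ are both scaled, and $1/(x-x_i)$ is bounded when $z$ is not scaled. When $z$ is scaled and $z_i$ is not, the last term is
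$$O(\lambda^d)+O(\lambda^{\min(\kappa,0)+\max(d,0)})=O(\lambda^d).$$

The families $\mathbf 1$, $xz\mathbf 1$ and $x(\mathcal E-z)\mathbf 1$ have types $0$, $\kappa+1$ and $\kappa$. Every term contributing to $v$ contains at least one factor $\mathcal E-z$. Since $\deg G_-+\kappa=\deg G_+-1$, the claim follows.

So $v/G_+$ is a polynomial that tends to $0$ at infinity. This contradicts $v\ne0$. Hence $V=0$, and $\tau=\tau_G$. ∎
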